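# Perelman's entropy and stability of Fano hypersurfaces under Ricci flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $d\ge3$ and let $n$ be large. We prove that the Kähler–Einstein metric on the Fermat hypersurface of degree $d$ and dimension $n$ is a local maximum of Perelman's entropy among all Riemannian metrics. The normalized Ricci flow of every $C^0$-close Riemannian metric converges to a Kähler–Einstein metric. The same holds for nearby hypersurfaces, so stable singularity models of the Ricci flow can have moduli and can have no symmetry. The main step is a pointwise curvature bound for the Kähler–Einstein metric, obtained from estimates for the Kähler–Ricci flow with constants independent of the dimension.

## 0. Introduction

This paper concerns the stability of Kähler–Einstein metrics under perturbations which need not be Kähler. On a Fano manifold $M$, such a metric can be scaled so that
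$$\operatorname{Ric}(g_{KE})=g_{KE}.$$
It is a critical point of Perelman's entropy $\nu$ and a model for a finite time singularity of the Ricci flow. It is called *dynamically stable* if the normalized Ricci flow of every nearby Riemannian metric converges to an Einstein metric which is again nearby, modulo diffeomorphisms. The singularity then cannot be perturbed away.

Tian and Zhu [TZ] proved that $g_{KE}$ is stable for the entropy among Kähler metrics of class $2\pi c_1(M)$, even when the complex structure varies, and they identified the neutral directions. In the other directions the known results point to instability. The metric is unstable whenever $b_2(M)\ge2$ [CHI, TZ], and even $\mathbb{CP}^n$ is dynamically unstable for $n\ge2$ [Kr2]. As far as we know, $\mathbb{CP}^1$ has been the only Kähler–Einstein Fano manifold known to be dynamically stable, and all simply connected positive Einstein manifolds known to be stable have been homogeneous.

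We prove that for every $d\ge3$ and all $n\ge n_0(d)$, the Kähler–Einstein metric on
$$\{z_1^d+\dots+z_{n+2}^d=0\}\subset\mathbb{CP}^{n+1},$$
and on every nearby hypersurface, is dynamically stable and is a local maximum of $\nu$ (Theorem 3.1). Both statements hold on a $C^0$-neighborhood in the space of all Riemannian metrics, and the limit of the flow is always Kähler. These stable metrics depend on $2\binom{n+d+1}{d}-2(n+2)^2$ real parameters, and the general one has trivial isometry group (Corollary 3.1). By contrast, the only entropy-stable shrinking hypersurfaces for the mean curvature flow are spheres and generalized cylinders [CM].

The difficulty is that stability depends on the curvature of $g_{KE}$, about which the existence theorems say nothing. We use $1/n$ as a small parameter. The induced metric is almost Einstein when $n$ is large, and we show that the Kähler–Ricci flow changes its curvature tensor by an amount which tends to zero as $n\to\infty$. The usual perturbation theory does not give this, since its constants depend on the dimension and on the diameter.

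Section 1 reduces the sign of the second variation to a curvature inequality. Section 2 proves the dimension-free estimates and verifies the inequality for Fermat hypersurfaces. Section 3 treats the Ricci flow of arbitrary nearby Riemannian metrics.

## 1. The second variation of $\nu(g)$

Throughout, $M$ is compact and connected, of real dimension $m=2n$. We write $|T|$ for the Hilbert–Schmidt norm of a tensor and $\|T\|$ for the operator norm of a 2-tensor. We put $\Delta=\operatorname{tr}\nabla^2$ and denote by $\Delta_H\ge0$ the Hodge Laplacian. The sectional curvatures are $R_{ijij}$, and
$$(\mathring Rh)_{ij}=R_{ikjl}h_{kl},\qquad \mathring Rg=\operatorname{Ric}.$$

Perelman's entropy [Pe] is $\nu(g)=\inf W(g,f,\tau)$, where
$$W(g,f,\tau)=(4\pi\tau)^{-m/2}\int_M\big[\tau(R+|\nabla f|^2)+f-m\big]e^{-f}dV$$
and the infimum is taken over $\tau>0$ and $f$ with $(4\pi\tau)^{-m/2}\int_M e^{-f}dV=1$. It is invariant under scaling and diffeomorphisms, and it is nondecreasing along the Ricci flow. If $\operatorname{Ric}(g)=g$, then by [CHI]
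$$\nu(g)=\log\frac{\operatorname{Vol}(g)}{(2\pi e)^{m/2}},\tag{1.1}$$
and for trace-free, divergence-free $h$,
$$\delta^2\nu(h,h)=\frac1{4\operatorname{Vol}(g)}\int_M\langle Lh,h\rangle\,dV,\qquad L=\Delta+2\mathring R .$$

Let $(g,J)$ be Kähler. A symmetric 2-tensor $h$ is *hermitian* if $h(J\cdot,J\cdot)=h$, and *anti-hermitian* if $h(J\cdot,J\cdot)=-h$. Define
$$\kappa(g)=\max\{\langle\mathring Rh,h\rangle:\ x\in M,\ h\in S^2T_x^*M\text{ hermitian},\ \operatorname{tr}h=0,\ |h|=1\}.$$
When $\operatorname{Ric}(g)=g$, we have three classical facts (see [Be, Chapters 2 and 12] and [Koi]).

**(a)** $\operatorname{tr}Lh=(\Delta+2)\operatorname{tr}h$ and $\operatorname{div}Lh=(2-\Delta_H)\operatorname{div}h$.

**(b)** $\Delta_H\ge2$ on 1-forms, and the eigenforms with eigenvalue $2$ are dual to real holomorphic vector fields.

**(c)** $L$ preserves hermitian and anti-hermitian tensors. An anti-hermitian tensor defines a $(0,1)$-form with values in the holomorphic tangent bundle $\Theta$, and on such tensors $-L$ is a positive multiple of the $\bar\partial$-Laplacian.

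**Proposition 1.1.** *Let $(M,g,J)$ be Kähler with $\operatorname{Ric}(g)=g$. Suppose that $H^0(M,\Theta)=0$ and $\kappa(g)<\frac12$. Then $L\le0$ on the space of all symmetric 2-tensors with $\int_M\operatorname{tr}h\,dV=0$, and its kernel there injects into $H^1(M,\Theta)$.*

*Proof.* The space is $L$-invariant by (a). By (c), it suffices to show that a hermitian tensor $h$ in it vanishes if $Lh=\lambda h$ with $\lambda\ge0$.

By (b), $\Delta_H>2$ on 1-forms. In particular, the nonzero eigenvalues of $-\Delta$ on functions exceed $2$. Hence (a) gives $\operatorname{div}h=0$ and $\operatorname{tr}h=0$. Integration by parts and the Ricci identity then give
$$\int_M\nabla_ih_{jk}\nabla_jh_{ik}=\int_M\big(\langle\mathring Rh,h\rangle-|h|^2\big).$$
Therefore
$$0\le\frac13\int_M|\nabla_ih_{jk}+\nabla_jh_{ki}+\nabla_kh_{ij}|^2=\int_M\big(|\nabla h|^2+2\langle\mathring Rh,h\rangle-2|h|^2\big).$$
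It follows that
$$0\le\int_M\langle Lh,h\rangle\le\int_M\big(4\langle\mathring Rh,h\rangle-2|h|^2\big)\le(4\kappa(g)-2)\int_M|h|^2,$$
and so $h=0$. ∎

## 2. The flow for a fixed complex structure

Let $M\subset\mathbb{CP}^{N-1}$ be a complex submanifold of dimension $n\ge3$ with $c_1(M)=r\,c_1(\mathcal O(1))$, $r>0$. Let $g_{FS}$ have holomorphic sectional curvature $4$. Then $g_0=2r\,g_{FS}|_M$ has Kähler class $2\pi c_1(M)$. The Kähler–Ricci flow
$$\partial_tg=-2E,\qquad E=\operatorname{Ric}-g,\qquad g(0)=g_0,\tag{2.1}$$
exists for all $t\ge0$ and preserves this class [Ca].

**Proposition 2.1.** *For every $\Lambda\ge1$ there are $\delta,C>0$, depending only on $\Lambda$, with the following property. Suppose that $M$ is invariant under a subgroup $G\subset U(N)$ acting irreducibly on $\mathbb C^N$, and that $g_0$ satisfies*
$$|\operatorname{Rm}|\le\Lambda,\qquad|E|+|\nabla E|\le\varepsilon,\qquad\frac{n+2}r\le1+\varepsilon\tag{2.2}$$
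*with $\varepsilon\le\delta(\log n)^{-2}$. Then (2.1) converges smoothly to a Kähler–Einstein metric $g_{KE}$, and*
$$\kappa(g_{KE})\le C\varepsilon\log n .$$

We need three lemmas. Until the end of the proof of the proposition, $C$ denotes constants which depend only on $\Lambda$, and not on $n$ or $N$.

The first lemma turns tensors into matrix-valued functions. At $x=[z]\in M$ we have $T^{1,0}_xM=\operatorname{Hom}(\mathbb Cz,V_x)$ for an $n$-dimensional subspace $V_x\subset z^\perp\subset\mathbb C^N$. Using $g_0$, a hermitian tensor $h$ defines a hermitian endomorphism of $V_x$. We extend it by zero to a hermitian $N\times N$ matrix $\hat h(x)$. Then
$$|\hat h|^2=\tfrac12|h|^2,\qquad\operatorname{tr}\hat h=\tfrac12\operatorname{tr}h.$$
We write $D$ for the ordinary differential of a matrix-valued function.

**Lemma 2.1.** *Under (2.2) we have $\kappa(g_0)\le2\varepsilon$. Moreover, with respect to $g_0$, every hermitian tensor field satisfies*
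$$|D\hat h|^2\le\tfrac12|\nabla h|^2+2\varepsilon|h|^2 .$$

*Proof.* We compute with $g_{FS}|_M$ and then rescale. Let $A^\gamma$ be the shape operators in an orthonormal normal frame, and put $\mathcal A=\sum_\gamma(A^\gamma)^2$. The Gauss equation gives
$$\operatorname{Ric}=2(n+1)-\mathcal A.\tag{2.3}$$
Hence, as endomorphisms,
$$\frac{2+\mathcal A}{2r}=\frac{n+2}r-1-E(g_0)\le2\varepsilon.\tag{2.4}$$

Each $A^\gamma$ is anti-hermitian, and so is orthogonal to hermitian tensors. For trace-free hermitian $h$, the Gauss equation therefore gives
$$\langle\mathring Rh,h\rangle=2|h|^2-\sum_\gamma\operatorname{tr}(A^\gamma hA^\gamma h)\le\operatorname{tr}\big((2+\mathcal A)h^2\big).$$
With (2.4), this proves the first assertion.

Let $\Pi$ be the orthogonal projection of $\mathbb C^N$ onto $V$. The Levi-Civita connection on $\operatorname{End}(T^{1,0}M)=\operatorname{End}(V)$ is induced by the connection $\Pi D$ on $V$. Thus
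$$D\hat h=\widehat{\nabla h}+(D\Pi)\hat h+\hat h(D\Pi),$$
and the three terms are mutually orthogonal. Take $|z|=1$, and identify tangent vectors with elements of $V_x$. For $v,\xi\in V_x$, the component of $(D_\xi\Pi)v$ along $z$ has norm $|\langle v,\xi\rangle_{\mathbb C}|$. The remaining component is the second fundamental form $A(\xi,v)$. Summing over a real orthonormal basis $\xi_a$, we get
$$\sum_a|(D_{\xi_a}\Pi)v|^2=\langle(2+\mathcal A)v,v\rangle .$$
So (2.4) gives $|(D\Pi)\hat h|^2_{g_0}\le2\varepsilon|\hat h|^2=\varepsilon|h|^2$. The same bound holds for the adjoint $\hat h(D\Pi)$. ∎

Along (2.1) we write
$$E=S+\sigma g,\qquad\operatorname{tr}S=0,$$
and set
$$\mu(t)=\max_M|S|+\max_M|\nabla E|,\qquad\mu_2(t)=\max_M|\nabla^2E|.$$
The trace part has to be kept separate, because $|\sigma g|=\sqrt m\,|\sigma|$.

Define bundle isometries $\iota_t:(TM,g_0)\to(TM,g(t))$ by $\partial_t\iota=E\circ\iota$ and $\iota_0=\mathrm{id}$. They commute with $J$ and with $G$. Let $D_t$ be the time derivative of tensors in this trivialization, and put $\square=D_t-\Delta$.

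We use the notation $T*T'$ in a restricted sense. It denotes a sum of a bounded number of contractions of $T\otimes T'$, with bounded coefficients, in which *every contracted pair has one index in $T$ and the other in $T'$*. The Cauchy–Schwarz inequality gives $|T*T'|\le C|T||T'|$, with $C$ independent of the dimension.

Hamilton's evolution equations and commutation formula [Ha1, Ha2], rescaled to (2.1), read
$$\square\operatorname{Rm}=\operatorname{Rm}*\operatorname{Rm}-2\operatorname{Rm},\qquad\square E=2\mathring RE,\tag{2.5}$$
$$\square\nabla T=\nabla\square T+\operatorname{Rm}*\nabla T-\nabla T.\tag{2.6}$$
These products are of the restricted kind. Indeed, the terms of $\operatorname{Rm}*\operatorname{Rm}$ have the form $\pm2R_{piqj}R_{pkql}$, and $\operatorname{Rm}*\nabla T$ has one term $2R_{abic}\nabla_bT_{\cdots c\cdots}$ for each index $i$ of $T$. Since $\mathring RE=\mathring RS+\sigma\operatorname{Ric}$, we also have
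$$\square|S|^2=-2|\nabla S|^2+4\langle\mathring RS,S\rangle+4\sigma|S|^2.\tag{2.7}$$

**Lemma 2.2.** *Let $0<s\le1$. Suppose that $|\operatorname{Rm}|\le2\Lambda$ and $|\sigma|\le1$ on $M\times[t_0,t_0+s]$. Then*
$$\sqrt s\,\mu(t_0+s)\le C\max_M|S|(t_0),\qquad\mu(t_0+s)+\sqrt s\,\mu_2(t_0+s)\le C\mu(t_0).$$

*Proof.* In the proof we let $s=t-t_0$ vary. From (2.5) and (2.6),
$$\begin{aligned}
\square|\operatorname{Rm}|^2&\le-2|\nabla\operatorname{Rm}|^2+C,\\
\square|\nabla\operatorname{Rm}|^2&\le-2|\nabla^2\operatorname{Rm}|^2+C|\nabla\operatorname{Rm}|^2,\\
\square|\nabla^2\operatorname{Rm}|^2&\le C|\nabla^2\operatorname{Rm}|\big(|\nabla^2\operatorname{Rm}|+|\nabla\operatorname{Rm}|^2\big).
\end{aligned}$$
Choose $\beta=\beta(\Lambda)>0$ small. The function $u=|\operatorname{Rm}|^2+\beta s|\nabla\operatorname{Rm}|^2$ satisfies $\square u\le C$, so it is bounded. Using this bound, we get $\square(u+\beta^2s^2|\nabla^2\operatorname{Rm}|^2)\le C$. The maximum principle thus gives Shi's estimates [Sh] in the form
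$$|\nabla\operatorname{Rm}|\le Cs^{-1/2},\qquad|\nabla^2\operatorname{Rm}|\le Cs^{-1}.\tag{2.8}$$

The contracted Bianchi identity says that $(n-1)\nabla\sigma=\operatorname{div}S$. Since $|\operatorname{div}S|^2\le m|\nabla S|^2$ and $n\ge3$,
$$|\nabla E|^2=|\nabla S|^2+m|\nabla\sigma|^2\le10|\nabla S|^2.\tag{2.9}$$

When $\mathring RE$ is differentiated $k\ge1$ times, the only term containing $E$ undifferentiated is
$$(\nabla^k\mathring R)E=\nabla^k\operatorname{Rm}*S+\sigma\nabla^kE.$$
So (2.5)–(2.9) imply
$$\begin{aligned}
\square|S|^2&\le-\tfrac15|\nabla E|^2+C|S|^2,\\
\square|\nabla E|^2&\le-2|\nabla^2E|^2+C|\nabla E|\big(|\nabla E|+s^{-1/2}|S|\big),\\
\square|\nabla^2E|^2&\le C|\nabla^2E|\big(|\nabla^2E|+s^{-1/2}|\nabla E|+s^{-1}|S|\big).
\end{aligned}$$
For small $\beta=\beta(\Lambda)$, the functions
$$u_1=|S|^2+\beta s|\nabla E|^2,\qquad u_2=|S|^2+|\nabla E|^2+\beta s|\nabla^2E|^2$$
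therefore satisfy $\square u_1\le Cu_1$ and $\square u_2\le Cs^{-1/2}u_2$. As $s^{-1/2}$ is integrable, the maximum principle gives both assertions. ∎

For $s\le t$, let $P_{s,t}u$ be the value at time $t$ of the solution of $\partial_tv=\Delta_{g(t)}v$ with $v(s)=u$. We apply $P_{s,t}$ to matrix-valued functions entry by entry. For a time-dependent function $u$,
$$\frac d{ds}P_{s,t}\,u(s)=P_{s,t}(\square u).\tag{2.10}$$
The next lemma is known (cf. [BGL, HN]). We include its short proof.

**Lemma 2.3.** *Every smooth function $u$ with values in a Euclidean space satisfies*
$$\big(e^{2(t-s)}-1\big)|DP_{s,t}u|^2_{g(t)}\le P_{s,t}|u|^2-|P_{s,t}u|^2\le P_{s,t}\big(|Du|^2_{g(s)}\big).$$

*Proof.* Put $v(\tau)=P_{s,\tau}u$ and $q(\tau)=P_{\tau,t}|Dv(\tau)|^2$. By (2.10), the middle expression equals $2\int_s^tq\,d\tau$. By (2.6), $\square|Dv|^2\le-2|Dv|^2$, so $q'\le-2q$. Hence
$$e^{2(t-\tau)}q(t)\le q(\tau)\le e^{-2(\tau-s)}q(s),$$
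and integration proves the lemma. ∎

*Proof of Proposition 2.1.* Put $\theta=\delta_1/\log n$, where $\delta_1=\delta_1(\Lambda)\le10^{-2}$ will be chosen below. We take $\delta\le\delta_1/4$, so that $\varepsilon\le\theta/4$. Let $T\in(0,\infty]$ be maximal such that, for $t<T$,
$$\|E\|\le\tfrac12,\qquad\mu(t)\le\theta,\qquad I(t):=\int_0^t(\mu+\mu_2)\le\theta.\tag{2.11}$$

*Step 1. The geometry on $[0,T)$.* Since $\operatorname{Ric}\ge\frac12g$, Myers' theorem gives $\operatorname{diam}\le\pi\sqrt{2m}$. The mean value of $\sigma$ is zero, because the Kähler class is $2\pi c_1(M)$. Also $|\nabla\sigma|\le|\nabla E|/\sqrt m$. The factors $\sqrt m$ cancel, and we obtain
$$|\sigma|\le\pi\sqrt2\max_M|\nabla E|,\qquad\|E\|\le5\mu.\tag{2.12}$$
In particular, $\frac12g_0\le g(t)\le2g_0$.

By the variation formula for the curvature, $D_t\operatorname{Rm}$ consists of four terms $\pm\nabla^2E$ with permuted indices, and of terms in which $E$ acts on one index of $\operatorname{Rm}$. Thus
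$$|D_t\operatorname{Rm}|\le4|\nabla^2E|+6\|E\|\,|\operatorname{Rm}| .$$
Integrating this and using Lemma 2.1, we find
$$|\operatorname{Rm}|\le2\Lambda,\qquad|\iota_t^*\operatorname{Rm}(t)-\operatorname{Rm}(0)|\le CI(t),\qquad\kappa(g(t))\le2\varepsilon+CI(t).\tag{2.13}$$

Next consider $B=\iota_t^{-1}\nabla^{g(t)}\iota_t-\nabla^{g_0}$. Under $\iota_t$, its time derivative is the tensor
$$(X,Y,Z)\mapsto(\nabla_ZE)(X,Y)-(\nabla_YE)(X,Z).$$
Hence $|B|_{g_0}\le3\theta$, and
$$|\nabla^{g_0}(\iota_t^*S)|_{g_0}\le\sqrt2\,|\nabla S|+6\theta|S|.$$

The tensor $\iota_t^*S$ is hermitian, trace-free and $G$-invariant. Let $\hat S$ be its matrix-valued function. By Lemma 2.1, (2.7), (2.12) and (2.13), there is $C_1=C_1(\Lambda)$ such that, with respect to $g(t)$,
$$|D\hat S|^2\le4|\nabla S|^2+C_1\theta|S|^2,\qquad\square|S|^2\le-2|\nabla S|^2+C_1\theta|S|^2.\tag{2.14}$$
Put $\ell=100\log n$, and fix $\delta_1$ so that $C_1\theta\ell\le\frac12$. In particular, $C_1\theta\le\frac1{200}$.

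*Step 2. Decay of $S$.* We claim that, if $t_0\ge0$ and $t_1=t_0+\ell<T$, then
$$\max_M|S|(t_1)\le\tfrac12\max_M|S|(t_0).\tag{2.15}$$
Let $a=\max_M|S|^2(t_0)$. By (2.14), $|S|^2\le2a$ on $[t_0,t_1]$, so $|\hat S|^2\le a$ there.

For $s\in[t_0,t_0+\ell/2]$, put $Z_s=P_{s,t_1}\hat S(s)$. This function takes trace-free values, and
$$Z_s(\gamma x)=\gamma Z_s(x)\gamma^{-1}\qquad(\gamma\in G).$$
Its mean value with respect to $g(t_1)$ is therefore trace-free and commutes with $G$. By Schur's lemma, this mean value is zero. The first inequality of Lemma 2.3 and the diameter bound now give
$$|Z_s|^2\le\frac{4\pi^2n}{e^{\ell}-1}\,a\le10^{-4}a\quad\text{on }M.\tag{2.16}$$

Fix $x\in M$, and set
$$y(s)=\big(P_{s,t_1}|S|^2\big)(x),\qquad w(s)=\big(P_{s,t_1}|\nabla S|^2\big)(x).$$
By (2.10) and (2.14),
$$y'\le-2w+C_1\theta y\quad\text{on }[t_0,t_1].$$
On the first half of this interval, the second inequality of Lemma 2.3, together with (2.14) and (2.16), gives
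$$\tfrac12y\le10^{-4}a+4w+C_1\theta y .$$
Hence $y'\le-\frac15y+10^{-4}a$ there. Since $y(t_0)\le a$,
$$y(t_0+\ell/2)\le\big(e^{-\ell/10}+5\cdot10^{-4}\big)a\le10^{-3}a .$$
On the second half we use only $y'\le C_1\theta y$. We obtain $|S|^2(x,t_1)=y(t_1)\le2\cdot10^{-3}a$, which proves (2.15).

*Step 3. Convergence.* By (2.14) and (2.15),
$$\max_M|S|(t)\le3\varepsilon\,2^{-t/\ell}\quad\text{on }[0,T).$$
We apply the first estimate of Lemma 2.2 on $[t-1,t]$ for $t\ge1$, and the second estimate on the intervals $[k,k+1]\cap[0,T)$, $k=0,1,\dots$. This gives
$$\mu(t)\le C\varepsilon\,2^{-t/\ell},\qquad I(t)\le C\varepsilon\log n.\tag{2.17}$$
If $\delta=\delta(\Lambda)$ is small, both right sides are at most $\theta/2$. In view of (2.12), all three bounds in (2.11) are then strictly improved. Hence $T=\infty$.

The curvature is bounded and $E$ decays exponentially. By Shi's estimates and interpolation, all derivatives of $E$ decay exponentially. The constants here may depend on $M$. So $g(t)$ converges smoothly to a Kähler–Einstein metric, and the bound for $\kappa$ follows from (2.13) and (2.17). ∎

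We now check (2.2) for the Fermat hypersurface. A smooth hypersurface of degree $d\ge3$ and dimension $n\ge3$ has $H^0(M,\Theta)=0$ [MM]. It therefore has at most one Kähler metric with $\operatorname{Ric}(g)=g$ [BM].

**Proposition 2.2.** *Let $d\ge3$. For all sufficiently large $n$, the Kähler–Einstein metric of the Fermat hypersurface of degree $d$ and dimension $n$ satisfies*
$$\kappa(g_{KE})\le C_d\,n^{-\frac1{2(d-1)}}\log n .$$

*Proof.* Here $N=n+2$ and $r=N-d$. We assume $N\ge2d$, put $\alpha=1/(d-1)$, and let $C$ depend only on $d$.

Let $G$ be generated by the permutations of the coordinates and by the diagonal matrices whose entries are $d$-th roots of unity. It preserves $F=\sum z_i^d$. The coordinate lines are pairwise inequivalent under the diagonal subgroup and are permuted transitively. So $G$ acts irreducibly.

Let $[z]\in M$ with $|z|=1$. Put $p_k=\sum_i|z_i|^{2k}$, with $p_0=N$. Chebyshev's sum inequality gives
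$$p_k\le Np_{k+1},\qquad p_{d-1}\ge N^{2-d}.\tag{2.18}$$
The vector $e=p_{d-1}^{-1/2}(\bar z_i^{\,d-1})_i$ is a unit normal. Divide the second and third derivatives of $F$ at $z$ by $F'(z)e=d\sqrt{p_{d-1}}$. This gives diagonal forms $Q$ and $Q'$ with entries
$$Q_{ii}=\frac{(d-1)z_i^{d-2}}{\sqrt{p_{d-1}}},\qquad Q'_{iii}=\frac{(d-1)(d-2)z_i^{d-3}}{\sqrt{p_{d-1}}}.$$
By (2.18) and the inequality $|z_i|^{2d-4}\le p_{d-1}^{1-\alpha}$,
$$|Q|^2\le CN,\qquad|Q'|^2\le CN^2,\qquad\|Q\|^2\le Cp_{d-1}^{-\alpha}\le CN^{1-\alpha}.\tag{2.19}$$

Near $[z]$ we parametrize $M$ by $Z(w)=z+w+f(w)e$, where $w\in V_{[z]}$ and $f=O(|w|^2)$ is holomorphic. Differentiating $F(Z(w))=0$ at $w=0$ gives, on $V_{[z]}$,
$$f''=-Q,\qquad f'''(u_1,u_2,u_3)=-Q'(u_1,u_2,u_3)+\sum_{\text{cyclic}}Q(u_1,e)\,Q(u_2,u_3).$$
In particular, $|f'''|\le CN$.

We first compute with $g_{FS}|_M$. The second fundamental form at $[z]$ is $f''e$. So the Gauss equation and (2.19) give
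$$|\operatorname{Rm}|\le CN,\qquad|\mathcal A|^2\le\|\mathcal A\|\operatorname{tr}\mathcal A\le CN^{2-\alpha}.\tag{2.20}$$
In unitary coordinates $w$, the Christoffel symbols vanish at $0$, and
$$\det\big(\partial_i\partial_{\bar j}\log|Z|^2\big)=\frac{|Z\wedge\partial_1Z\wedge\dots\wedge\partial_nZ|^2}{|Z|^{2n+2}}=\frac{1+\sum_k|f_k|^2+O(|w|^4)}{|Z|^{2n+2}} .$$
Thus the Ricci form is
$$2(n+1)\,\omega_{FS}|_M-\sqrt{-1}\sum f_{ki}\overline{f_{kj}}\,dw_i\wedge d\bar w_j+O(|w|^2).$$
It follows that $\nabla_lR_{i\bar j}=-\sum_kf_{kil}\overline{f_{kj}}$ at $0$, and
$$|\nabla\operatorname{Ric}|\le C\|f''\|\,|f'''|\le CN^{(3-\alpha)/2}.\tag{2.21}$$

Now we rescale by $2r$, which lies in $[N,2N]$. By (2.3), $E(g_0)=(2(d-1)-\mathcal A)/(2r)$ as an endomorphism. So (2.20) and (2.21) give, for $g_0$,
$$|\operatorname{Rm}|\le C,\qquad|E|+|\nabla E|\le CN^{-\alpha/2}.$$
Finally, $(n+2)/r=1+d/r$. Hence (2.2) holds with $\Lambda=C$ and $\varepsilon=Cn^{-\alpha/2}$, and Proposition 2.1 applies for large $n$. ∎

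## 3. The flow for arbitrary Riemannian metrics

We now drop the Kähler condition and the symmetry, and consider the normalized Ricci flow
$$\partial_tg=-2\operatorname{Ric}(g)+\frac2m\bar R(g)\,g,\tag{3.1}$$
where $\bar R(g)$ is the mean scalar curvature.

**Theorem 3.1.** *For every $d\ge3$ there is $n_0(d)$ such that, for each $n\ge n_0(d)$, the Fermat polynomial has a neighborhood $\mathcal U$ in the space of forms of degree $d$ on $\mathbb C^{n+2}$ with the following property. For $F\in\mathcal U$, the hypersurface $M=\{F=0\}$ has a Kähler–Einstein metric $g_{KE}$. There is $\eta>0$ such that every smooth Riemannian metric $g$ on $M$ with $|g-g_{KE}|_{C^0}<\eta$ satisfies:*

1. *The flow (3.1) starting at $g$ exists for all time and converges exponentially, in every $C^k$, to a metric $g_\infty$. This metric is Kähler–Einstein for a complex structure in which $M$ is again a smooth hypersurface of degree $d$. As $g\to g_{KE}$ in $C^0$, the limit $g_\infty$ tends smoothly to $g_{KE}$ modulo diffeomorphisms.*
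2. *$\nu(g)\le\nu(g_{KE})$, and equality implies that $g$ is Kähler–Einstein.*

**Remark 3.1.** The theorem fails for $d=1$ in every dimension $n\ge2$ [Kr2], although $\kappa$ is small there too. The instability comes from the holomorphic vector fields, which are absent when $d\ge3$.

In the next lemma and proposition, $(M,\bar g,J)$ is any Kähler–Einstein manifold satisfying the hypotheses of Proposition 1.1. Let
$$\xi(g)^k=g^{ij}\big(\Gamma(g)^k_{ij}-\Gamma(\bar g)^k_{ij}\big)$$
be DeTurck's vector field. It vanishes exactly when $\mathrm{id}:(M,g)\to(M,\bar g)$ is harmonic.

**Lemma 3.1.** *There is a smooth family of Kähler structures $(g_b,J_b)$, for $b$ near $0$ in $H^1(M,\Theta)$, with $(g_0,J_0)=(\bar g,J)$, such that $J_b$ is the Kuranishi family and*
$$\operatorname{Ric}(g_b)=g_b,\qquad\xi(g_b)=0,\qquad\operatorname{Vol}(g_b)=\operatorname{Vol}(\bar g).$$
*The differential of $b\mapsto g_b$ at $0$ is injective.*

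*Proof.* By Kodaira–Nakano vanishing, $H^2(M,\Theta)=0$. So the Kuranishi family $J_b$ is parametrized by a neighborhood of $0$ in $H^1(M,\Theta)$, and its Kodaira–Spencer map is bijective [Kod].

Let $\omega$ be the Kähler form of $\bar g$, and let $\omega_b$ be the Ricci form of the volume form $\omega^n$ with respect to $J_b$. Then $\omega_0=\omega$, so $\omega_b$ is Kähler for small $b$. Consider the equation
$$(\omega_b+\sqrt{-1}\,\partial_b\bar\partial_b\varphi)^n=e^{-\varphi}\omega^n .$$
Its linearization at $b=0$, $\varphi=0$ is $\frac12\Delta+1$, which is invertible by (b). The implicit function theorem gives a smooth family of Kähler–Einstein metrics $g_b$. Each has volume $(2\pi)^nc_1(M)^n/n!$.

The Jacobi operator of the identity map of $(M,\bar g)$ is $\Delta_H-2$, which is also invertible. So there is a smooth family of harmonic diffeomorphisms $(M,g_b)\to(M,\bar g)$ through the identity. Pushing $(g_b,J_b)$ forward by them, we obtain $\xi(g_b)=0$.

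Suppose that $\dot g=0$ in some direction $\dot b$. Differentiating $\nabla^{g_b}J_b=0$ shows that $\dot J$ is parallel. It is also skew-symmetric and anticommutes with $J$. So it defines a parallel $(2,0)$-form, and this vanishes on a Fano manifold. Hence $\dot J=0$, and $\dot b=0$ by the injectivity of the Kodaira–Spencer map. ∎

We shall use the following theorem of Prüss, Simonett and Zacher [PSZ, Theorem 2.1]. Let $X_1\subset X_0$ be densely embedded Banach spaces, let $1<p<\infty$, and put $X_\gamma=(X_0,X_1)_{1-1/p,p}$. Consider
$$\dot u+A(u)u=H(u),$$
where $(A,H)$ is a $C^1$ map from an open subset of $X_\gamma$ to $\mathcal B(X_1,X_0)\times X_0$. Let $u_*$ be an equilibrium such that $A(u_*)$ has maximal $L^p$-regularity, and let $\dot v=\mathcal Lv$ be the linearized equation at $u_*$. Assume that:

- near $u_*$, the equilibria form a finite-dimensional $C^1$ manifold in $X_1$ with tangent space $\ker\mathcal L$;
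- $0$ is a semisimple eigenvalue of $\mathcal L$, and the rest of the spectrum lies in $\{\operatorname{Re}\lambda<0\}$.

Then $u_*$ is stable in $X_\gamma$. Moreover, every solution starting close enough to $u_*$ exists for all time and converges exponentially in $X_\gamma$ to an equilibrium.

**Proposition 3.1.** *Let $g$ be a smooth metric sufficiently $C^0$-close to $\bar g$. Then the flow (3.1) starting at $g$ converges exponentially, in every $C^k$, to $c\,\phi^*g_b$ for some $c>0$, some $b$ and some diffeomorphism $\phi$. Here $(c,b)\to(1,0)$ as $g\to\bar g$ in $C^0$. Moreover $\nu(g)\le\nu(\bar g)$, and equality implies $g=c\,\phi^*g_b$.*

*Proof.* Consider the normalized Ricci–DeTurck flow
$$\partial_tg=\Phi(g):=-2\operatorname{Ric}(g)+\frac2m\bar R(g)\,g+\operatorname{Lie}_{\xi(g)}g.\tag{3.2}$$
Take $X_0=L^p$ and $X_1=W^{2,p}$ with $p>m+2$, so that $X_\gamma\subset C^1$. After an integration by parts, $\bar R(g)$ involves only $g$ and its first derivatives. So (3.2) has the form above, with $A(g)=-g^{ij}\bar\nabla_i\bar\nabla_j$. The operator $A(\bar g)=-\Delta$ has maximal $L^p$-regularity.

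The linearization of $\Phi$ at $\bar g$ is
$$\mathcal Lh=Lh-\frac{2}{m\operatorname{Vol}(\bar g)}\Big(\int_M\operatorname{tr}h\,dV\Big)\bar g .$$
It has compact resolvent and is symmetric in $L^2$, so its spectrum consists of real semisimple eigenvalues. We have $\mathcal L\bar g=0$, and $\mathcal L=L$ on the orthogonal complement of $\bar g$. By Proposition 1.1,
$$\mathcal L\le0,\qquad\dim\ker\mathcal L\le1+\dim_{\mathbb R}H^1(M,\Theta).\tag{3.3}$$

Let $\Phi^\perp$ be the component of $\Phi$ orthogonal to $\ker\mathcal L$. By the implicit function theorem, the zeros of $\Phi^\perp$ near $\bar g$ form a manifold with tangent space $\ker\mathcal L$. This manifold contains all nearby equilibria, including the metrics $c\,g_b$. By Lemma 3.1, these metrics form an immersed manifold of dimension $1+\dim_{\mathbb R}H^1(M,\Theta)$. By (3.3), the two manifolds coincide near $\bar g$.

The theorem quoted above therefore applies. An equilibrium which is close to $\bar g$ in $X_\gamma$ is close in $X_1$, by elliptic estimates. So if $g$ is $C^2$-close to $\bar g$, the solution of (3.2) converges exponentially in $X_\gamma$ to some $c\,g_b$ with $(c,b)$ close to $(1,0)$. Parabolic regularity and interpolation give exponential convergence in every $C^k$. Since $\xi(c\,g_b)=0$, the vector fields $\xi(g(t))$ decay exponentially in every $C^k$. The diffeomorphisms which convert (3.2) into (3.1) then converge, and so does (3.1).

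For $C^0$-close metrics we use the smoothing estimate of Koch and Lamm [KL], in the form given for closed manifolds in [Bu]. It says that, for small $|g-\bar g|_{C^0}$, the unnormalized Ricci–DeTurck flow with background $\bar g(t)=(1-2t)\bar g$ exists for a definite time and satisfies
$$|\bar\nabla^k(g(t)-\bar g(t))|\le C_k\,t^{-k/2}\,|g-\bar g|_{C^0}.$$
After a fixed time, a rescaling and a diffeomorphism, we are thus in the previous case.

The entropy is nondecreasing along (3.1). Being an infimum of continuous functionals, it is also upper semicontinuous in $C^2$. Hence, by (1.1),
$$\nu(g)\le\nu(c\,\phi^*g_b)=\nu(\bar g).$$
Suppose that equality holds. Then $\nu$ is constant along the flow. For large $t$ the scalar curvature is positive, so the infimum defining $\nu(g(t))$ is attained. Perelman's monotonicity formula then shows that $g$ is a gradient shrinking soliton, and (3.1) moves it by diffeomorphisms. The maximum norm of the trace-free Ricci tensor is therefore constant in $t$, and it tends to zero. So $g$ is Einstein and equals its own limit. ∎

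*Proof of Theorem 3.1.* By Proposition 2.2, we can choose $n_0(d)$ so that the Kähler–Einstein metric of the Fermat hypersurface has $\kappa<\frac12$ for $n\ge n_0(d)$. Apply Lemma 3.1 to this metric. For small $b$ we still have $\kappa(g_b)<\frac12$.

The Kuranishi family is complete, so every hypersurface near the Fermat one is biholomorphic to some $(M,J_b)$ with $b$ small. It therefore has a Kähler–Einstein metric satisfying the hypotheses of Proposition 1.1, and Proposition 3.1 applies to it. Finally, for $n\ge3$, every small deformation of a smooth hypersurface is a hypersurface of the same degree [Kod]. ∎

**Corollary 3.1.** *For $d\ge3$ and $n\ge n_0(d)$, the dynamically stable Einstein metrics of Theorem 3.1 depend, up to isometry, on*
$$2\binom{n+d+1}{d}-2(n+2)^2$$
*real parameters. For $F$ in a dense open subset of $\mathcal U$, the isometry group is trivial.*

*Proof.* By the Lefschet theorem, $b_2(M)=1$. An isometry between two of these metrics preserves harmonic 2-forms, so it preserves the Kähler form up to sign. It is therefore holomorphic or antiholomorphic. Biholomorphisms between the hypersurfaces are linear, since $\mathcal O(1)$ generates the Picard group. Hence $F$ and $F'$ give isometric metrics exactly when $F'$ is $GL(n+2,\mathbb C)$-equivalent to $F$ or to $\bar F$. The stabilizers are finite, which gives the number of parameters.

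A general hypersurface has no nontrivial holomorphic automorphism [MM]. As the orbits have positive codimension, there is a nonconstant $GL(n+2,\mathbb C)$-invariant rational function $j$ of $F$ with real coefficients. If $F$ is equivalent to $\bar F$ and $j(F)$ is defined, then $j(F)$ is real. This happens only on a nowhere dense set, so the general hypersurface has no antiholomorphic automorphism either. ∎

**Remark 3.2.** If a trace-free hermitian tensor $h$ is diagonal with entries $h_i$, then for these metrics
$$\sum_{i,j}R_{ijij}(h_i-h_j)^2=2\big(|h|^2-\langle\mathring Rh,h\rangle\big)\ge|h|^2.$$
So they have positive quadratic orthogonal bisectional curvature, although the manifolds are not homogeneous. This disproves the conjecture, recorded in [LWZ, CT], that a compact simply connected irreducible Kähler manifold on which this curvature is nonnegative must be a Kähler C-space.

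**Remark 3.3.** We have not computed $n_0(d)$, and the method gives nothing in low dimensions. It also covers only a neighborhood of the Fermat polynomial. We do not know whether every Kähler–Einstein hypersurface of degree $d\ge3$ is dynamically stable when $n$ is large.

**Notes.** The relation between local maxima of $\nu$ and dynamical stability is due to Kröncke [Kr1, Kr2]. Stability of symmetric spaces is studied in [CH], and stable homogeneous examples which are not symmetric were found in [SSW, Sc]. For the Kähler–Ricci flow near a Kähler–Einstein metric, see [TZ, SW]. For Riemannian perturbations, see [DWW] on Kähler–Einstein metrics of nonpositive scalar curvature, [HM] on compact Kähler–Ricci solitons, and [LT] on steady and expanding ones. The existence of Kähler–Einstein metrics on Fermat hypersurfaces is known [Ti, AGP].

The symmetrized Bochner formula in Section 1 is standard (cf. [HMS]). The passage from linear to nonlinear stability in Section 3 follows a familiar pattern (cf. [GIK]). Flowing an almost Einstein metric to a nearby Einstein metric under a spectral hypothesis goes back to Ye [Ye]. The use of symmetry to improve a Poincaré inequality is in the spirit of [BC]. What is new here is the dimension-free estimate of Proposition 2.1, the curvature bound of Proposition 2.2, and their consequences.
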